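# The spherical Bloch theorem: the sharp rate, a gap for rational functions, and a conjecture of Bonk and Eremenko

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Write $D(r)=\{|z|<r\}$ and $\mathbb D=D(1)$. For a nonconstant meromorphic function $f$, let $\mathfrak B(f)$ be the supremum of the radii of open discs on the unit sphere in which a branch of $f^{-1}$ exists. Put $b_0=\arccos(1/3)$. For functions in $\mathbb D$ put
$$\|f\|=\sup_{z\in\mathbb D}\frac{(1-|z|^2)|f'(z)|}{1+|f(z)|^2},\qquad C_0(\varepsilon)=\sup\{\|f\|:\mathfrak B(f)\le b_0-\varepsilon\}.$$

For $1<q\le3$ define $R_q$ by $\cos R_q=\cot(\pi q/6)/\sqrt3$. This is the circumradius of the equilateral spherical triangle $T_q$ with angles $\pi q/3$, and $R_2=b_0$.

A **$(q,\varepsilon)$-surface** is a connected oriented surface without boundary, tiled locally finitely and side to side by spherical triangles of circumradius at most $R_q-\varepsilon$, with total angle $\Theta_v\ge2\pi q$ at every vertex $v$.

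### Previous results

Improving the bounds $\pi/4$ of Ahlfors and $\pi/3$ of Pommerenke, Bonk and Eremenko [2] proved the sharp inequality $\mathfrak B(f)\ge b_0$ for functions in $\mathbb C$. They deduced it from the finiteness of $C_0(\varepsilon)$. To my knowledge, the following three matters have remained open.

1. The proof in [2] gives no bound on the growth of $C_0(\varepsilon)$ as $\varepsilon\to0$; see Remark 5 there.
2. Rational functions satisfy $\mathfrak B(f)>b_0$ [1]. Whether $b_0$ is best possible for them is asked in [1] and again in Eremenko's survey [3, §2].
3. Remark 1 of [2] conjectures that, for $1<q\le3$ and $\varepsilon>0$, every complete open simply connected $(q,\varepsilon)$-surface is the image of the hyperbolic disc under a quasiconformal Lipschitz homeomorphism, with constants depending only on $q$ and $\varepsilon$. This is proved in [2] for $q=2,3$. For other $q$, Oh [4] proved hyperbolicity under the additional assumption that all angles of the triangles are bounded below.

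### New results

We settle all three.

**Theorem 1.** *There are absolute constants $c,C>0$ such that $C_0(\varepsilon)\le C\varepsilon^{-1/4}$ for $0<\varepsilon<b_0$, and $C_0(\varepsilon)\ge c\varepsilon^{-1/4}$ for all small $\varepsilon$. Thus every nonconstant meromorphic function in $\mathbb D$ satisfies*
$$\mathfrak B(f)\ge b_0-(C/\|f\|)^{4},$$
*and the exponent $4$ is best possible.*

For a function in the plane this strengthens $\mathfrak B(f)\ge b_0$ to $\mathfrak B(f|_{D(r)})\ge b_0-O(r^{-4})$.

**Theorem 2.** *There is an absolute constant $\delta_0>0$ such that every nonconstant rational function, of any degree, satisfies $\mathfrak B(f)\ge b_0+\delta_0$.*

**Theorem 3.** *Let $1<q<3$ and $\varepsilon>0$. Every open simply connected $(q,\varepsilon)$-surface $S$ is conformally equivalent to $\mathbb D$. The conformal map $\mathbb D\to S$ is $C(q)\varepsilon^{-1/4}$-Lipschitz with respect to the hyperbolic metric.*

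This proves the conjecture, with a conformal map in place of a quasiconformal one. The case $q=3$ of the conjecture follows by decreasing $q$ slightly.

Finally, the radius $b_0$ itself need not be attained.

**Theorem 4.** *There is a nonconstant meromorphic function in $\mathbb C$ with no inverse branch in any disc of radius $b_0$.*

We do not compute numerical values of the constants. The upper bounds in Theorems 1 and 3 use compactness.

### Tools

We use three facts from [2].

* **(F1)** [2, Lemma 2.3 and the discussion after it; proved in [1]]. Suppose $f$ is nonconstant and meromorphic on a Riemann surface, has no asymptotic values, and $\mathfrak B(f)<\pi/2$. Then the surface, with the pulled-back spherical metric, is tiled by triangles of circumradius at most $\mathfrak B(f)$ whose vertices are the critical points. It is therefore a $(2,b_0-\mathfrak B(f))$-surface.
* **(F2)** [2, Lemma 2.2]. Given $f$ in $\mathbb D$ and $t>0$, there is a meromorphic $g$ in $\mathbb D$ without asymptotic values such that $\mathfrak B(g)\le\mathfrak B(f)+t$ and the spherical derivative of $g$ at $0$ is at least $1-t$ times that of $f$.
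* **(F3)** [2, Lemma 2.4]. Central projection of a spherical triangle of circumradius $R<\pi/2$ onto its *chord triangle*, the Euclidean triangle with the same vertices, is $\sec R$-bi-Lipschitz.

We also use standard facts on subharmonic functions [5] and quasiconformal maps [6]. Among them is the Schwarz lemma $|\chi(z)|\le4|z|^{1/K}$ for $K$-quasiconformal maps of $\mathbb D$ into itself fixing $0$.

The idea of flattening triangles by applying a function to their chords, and of comparing with isosceles triangles, comes from [2]. The main new ingredients are a summation-by-parts inequality (§3), a flattening function that works for every $q$ (§4), and a rescaling argument that loses nothing in the exponent (§5).

In §§2–5 we fix $q\in(1,3)$. Positive constants $c,C$ depend only on $q$ unless stated otherwise.

## 2. The defect of a triangle

Let $T$ have circumradius $R<\pi/2$. Write the angles of its chord triangle as $\pi/2-x_i$, so that $x_1+x_2+x_3=\pi/2$. Then $x_i$ is the signed angle between the $i$th chord and the radii at its ends. The corresponding angle on the sphere is
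$$\vartheta(x_i)=\arctan(\tan x_i/\cos R).$$
So the angle of $T$ at the third vertex is
$$\gamma=\vartheta(x_1)+\vartheta(x_2)=\int_{-x_2}^{x_1}\vartheta'(x)\,dx. \tag{1}$$
The function $\vartheta'$ is even, decreasing in $|x|$, and at least $\cos R$.

Let $\sigma_T$ be the angle sum of $T$, and put $e_T=\pi q-\sigma_T$. Let $\eta_T$ be the largest absolute difference between a side of $T$ and the side of $T_q$. Put $R^*=(R_q+\pi/2)/2$ and $t_\pm=\max(\pm t,0)$.

**Lemma 1.** *If $R\le R^*$, then $e_T\ge c\eta_T^2+c(R_q-R)_+-C(R_q-R)_-$.*

*Proof.* Put $X_i=\tan x_i$ and $k=\sec R$. Then $\sum_{i<j}X_iX_j=1$, and the area $A=2\sum\vartheta(x_i)-\pi$ satisfies
$$\cot\frac A2=\frac{k}{k^2-1}\Big(\sum X_i-k^2X_1X_2X_3\Big).$$
The sums $X_i+X_j$, $i\ne j$, are positive. Hence $X_1X_2X_3\le3^{-3/2}$ and
$$\sum X_i=\Big(3+\tfrac12\sum_{i<j}(X_i-X_j)^2\Big)^{1/2}.$$
Thus $A\le A_R:=6\arctan(k/\sqrt3)-\pi$, the area in the equilateral case.

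If $|R-R_q|$ and $A_R-A$ are small, the same formulas give $\sum(X_i-X_j)^2\le C(A_R-A)$, and therefore
$$\eta_T^2\le C(A_R-A+|R-R_q|).$$
Otherwise this last inequality is trivial. Finally, $e_T=(A_{R_q}-A_R)+(A_R-A)$, and $A_R$ is smooth and strictly increasing, with positive derivative at $R_q$. ∎

## 3. Summation by parts and the proof of Theorem 2

In this section $\varepsilon$ may be negative, provided $R_q-\varepsilon\le R^*$.

Call a vertex *irregular* if its degree is not $6$. Let $S^\triangle$ be obtained from $S$ by replacing every triangle by a unit equilateral Euclidean triangle. It is flat away from the irregular vertices.

**Lemma 2.** *Let $S$ be a $(q,\varepsilon)$-surface and $N\ge1$. Let $\psi:S^\triangle\to[0,1]$ have compact support and be constant on the star of each irregular vertex. Suppose that $\psi$ is smooth away from those vertices, with $|\nabla\psi|\le L/N$ and $|\nabla^2\psi|\le L/N^2$. Let $m$ be the number of triangles meeting its support, and let $\psi_T=\min_T\psi$. Then*
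$$\sum_v(\Theta_v-2\pi q)\psi(v)^4+c\sum_T(\eta_T^2+\varepsilon_+)\psi_T^4\le\frac{\pi q}3\sum_v(\deg v-6)\psi(v)^4+Cm(N^{-4}+\varepsilon_-), \tag{2}$$
*where $C$ also depends on $L$.*

*Proof.* Let $\alpha_{T,v}$ be the angle of $T$ at $v$. Then
$$\Theta_v-2\pi q-\frac{\pi q}3(\deg v-6)=\sum_{T\ni v}\Big(\alpha_{T,v}-\frac{\pi q}3\Big). \tag{3}$$
Multiply by $\phi(v)$, where $\phi=\psi^4$, and sum over $v$. The right side becomes
$$-\sum_Te_T\,\frac13\sum_{v\in T}\phi(v)+Z,\qquad Z=\sum_T\sum_{v\in T}\Big(\alpha_{T,v}-\frac{\sigma_T}3\Big)\phi(v).$$
By Lemma 1, the first term is at most $-c\sum(\eta_T^2+\varepsilon_+)\psi_T^4+Cm\varepsilon_-$.

To estimate $Z$, let $\delta_i$ be the side of $T$ opposite its angle $\alpha_i$, minus the side of $T_q$. Taylor expansion at $T_q$ and symmetry give
$$\alpha_i-\sigma_T/3=\beta(2\delta_i-\delta_j-\delta_l)+r_i,\qquad |r_i|\le C\eta_T^2,\qquad \sum r_i=0,$$
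where $\beta$ depends only on $q$. The bound on $r_i$ is trivial when $\eta_T$ is not small, so it holds for all $T$.

Since $\sum r_i=0$, the remainders of $T$ contribute to $Z$ at most
$$C\eta_T^2\operatorname{osc}_T\phi\le C\eta_T^2(\psi_T+N^{-1})^3N^{-1}.$$

Collect the linear terms by edges. An edge with deviation $\delta$, endpoints $v_1,v_2$ and opposite vertices $w_1,w_2$ contributes
$$2\beta\delta\,[\phi(w_1)+\phi(w_2)-\phi(v_1)-\phi(v_2)].$$
The two adjacent triangles form a rhombus, whose diagonals bisect each other. So the bracket is bounded by $C\sup|\nabla^2\phi|$ over the rhombus. The contribution is at most $C\eta_T(\psi_T+N^{-1})^2N^{-2}$, where $T$ is either adjacent triangle.

Since $\eta_T\le\pi$, Young's inequality gives $|Z|\le t\sum\eta_T^2\psi_T^4+C_tmN^{-4}$ for every $t>0$. Taking $t$ small proves (2). ∎

**Corollary 3.** *Let $\varepsilon>0$ and $N\ge10$. If no irregular vertex lies within distance $N$ of a point $x\in T$ in $S^\triangle$, then $\varepsilon\le CN^{-4}$ and $\eta_T\le C/N$.*

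*Proof.* The exponential map at $x$ is a local isometry of $D(N)$ into $S^\triangle$. Pull the triangles back by it. The proof of Lemma 2 is local, so it applies to this piece of the regular tiling, with a cutoff $\psi$ equal to $1$ on $D(N/4)$ and supported in $D(N/2)$. We obtain $\sum(\eta_T^2+\varepsilon)\psi_T^4\le CN^{-2}$, which gives both claims. ∎

**Proof of Theorem 2.** Take $q=2$. Suppose $f$ is rational and $\mathfrak B(f)\le b_0+\delta_0\le R^*$. By (F1), the sphere becomes a $(2,-\delta_0)$-surface $S$. Euler's formula gives $\sum_v(\deg v-6)=-12$.

Let $W>0$ be the sum of the degrees of the irregular vertices, and let $\rho$ be the distance to these vertices in $S^\triangle$. Fix $N\ge1$. Where $\rho>N$, use the exponential map to convolve the indicator of $\{\rho\le3N\}$ with a standard radial mollifier of radius $N$. The result $\psi$ equals $1$ where $N<\rho\le2N$, and we extend it by $1$ to $\{\rho\le N\}$. It satisfies the hypotheses of Lemma 2 with an absolute constant $L$.

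The triangles meeting its support lie in $\{\rho\le5N\}$. Every point is joined to a nearest irregular vertex by a straight segment, so this set has area at most $\frac\pi6W(5N)^2$. Hence $m\le CWN^2$, and the right side of (2) is at most
$$-8\pi+CW(N^{-2}+\delta_0N^2).$$

At an irregular vertex, $|\deg v-6|\ge\frac17\deg v$. Also $|\alpha_{T,v}-\pi q/3|\le C\eta_T$. So (3) gives
$$\deg v\le C(\Theta_v-4\pi)+\sum_{T\ni v}C\eta_T\le C(\Theta_v-4\pi)+\tfrac12\deg v+C'\sum_{T\ni v}\eta_T^2.$$
Summing over the irregular vertices shows that the left side of (2) is at least $cW$. Thus
$$c\le C(N^{-2}+\delta_0N^2).$$
This is false if we choose first $N$ large and then $\delta_0$ small. ∎

## 4. A flat model for every $q$

In this section all triangles have circumradius $R\le R_q$. Put
$$\mu=\frac q{\sin(\pi q/3)}-\frac2{\sqrt3}>0,\qquad F(s)=\frac s{1+s}.$$
Scale the chord triangle of $T$ by the factor $\mu/(2\sin R_q)$, and call its sides $a,b,c$. Its circumdiameter is $d=\mu\sin R/\sin R_q\le\mu$.

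Let $2x$ be its angle opposite $c$. Let $\gamma$ be the corresponding angle of $T$, and $\hat\gamma$ the corresponding angle of the Euclidean triangle with sides $F(a),F(b),F(c)$.

**Lemma 4.** *We have $\hat\gamma\ge\gamma/q$. Moreover, $(1+\mu)\cos R_q>1/q$.*

*Proof. Reduction to isosceles triangles.* Put $P=(1+a)(1+b)$. We have
$$F(a)-F(b)=\frac{a-b}P,\qquad (a-b)^2=c^2-4ab\sin^2x,\qquad a+b-c=\frac{4ab\cos^2x}{a+b+c}.$$
The half-angle formula therefore gives
$$\sin^2\frac{\hat\gamma}2=\frac{F(c)^2-(F(a)-F(b))^2}{4F(a)F(b)}=\frac{\sin^2x}P+\frac{F(c)^2}4\Big(1+\frac{1+c}P\Big)\Big(1+\frac{4\cos^2x}{a+b+c}\Big). \tag{4}$$
Move the vertex opposite $c$ to the midpoint of its arc of the circumcircle. This preserves $c,x,R$ and maximizes both $a+b$ and $ab$. Denote the new angles by $\gamma_0,\hat\gamma_0$. By (4) and (1),
$$\hat\gamma\ge\hat\gamma_0,\qquad \gamma\le\gamma_0=2\vartheta(x).$$
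The new legs are $a_0=d\cos x$, and
$$\sin\frac{\hat\gamma_0}2=\frac{(1+a_0)\sin x}{1+2a_0\sin x}. \tag{5}$$

*Reduction to $R=R_q$.* Keep the spherical length $2h$ of the legs fixed, and increase $\theta=\gamma_0/2$. Then $a_0$ is fixed, $\sin x=\cos h\sin\theta$, and $\tan R=\tan h/\cos\theta$. Since $\sin\theta/\sin(\theta/q)$ decreases, (5) shows that $\sin(\hat\gamma_0/2)/\sin(\theta/q)$ decreases. So we may assume $R=R_q$.

*The extremal case.* Put $y=\theta/q\in(0,\pi/(2q))$. Then $a_0=\mu\cos x$ and $\cot x=\cot(qy)/\cos R_q$. By (5), we must prove
$$\sin x-\sin y\ge\mu\sin x\cos x\,(2\sin y-1).$$
Expanding $\sin y=\sin(x-(x-y))$ shows that $\sin x-\sin y\ge\cos x\sin(x-y)$. After division by $\sin x\cos x\sin y$, it therefore suffices to prove
$$G(y):=\cot y-\frac{\cot qy}{\cos R_q}+\mu(\csc y-2)\ge0.$$
Now $G(\pi/6)=0$, and
$$\sin^2y\;G'(y)=\frac q{\cos R_q}\,\frac{\sin^2y}{\sin^2qy}-1-\mu\cos y.$$
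The right side is strictly increasing, and it vanishes at $\pi/6$ by the choice of $\mu$. Hence $G\ge0$. Its limit as $y\to0$ is negative, which is the second assertion. ∎

To obtain a bi-Lipschitz model we make $F$ linear near $0$. For $0<\tau<\mu$ put
$$F_\tau(s)=\frac s{1+\max(s,\tau)}.$$
This function is increasing and concave. So $F_\tau(a),F_\tau(b),F_\tau(c)$ are the sides of a Euclidean triangle $\tilde T$, of diameter less than $1$.

A *barycentric map* between two triangles is a vertex-preserving affine map, where spherical triangles are first identified with their chord triangles by central projection. Its restriction to a side depends only on that side and its image.

**Lemma 5.** *There is $\tau=\tau(q)$ such that, for all $T$, each angle $\tilde\gamma$ of $\tilde T$ satisfies $\tilde\gamma\ge\gamma/q$. The barycentric maps $T\to\tilde T$ are uniformly bi-Lipschitz.*

*Proof.* Suppose the angle inequality fails for a sequence of triangles with $\tau\to0$. By Lemma 4, their shortest scaled chords are less than $\tau$. After passing to a subsequence there are two cases.

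*Case 1: all sides tend to $0$.* On the relevant range, $1-o(1)\le F_\tau'\le1$. Since $|F_\tau(a)-F_\tau(b)|\le F_\tau(|a-b|)$,
$$\sin^2\frac{\tilde\gamma}2\ge\frac{F_\tau(c)^2-F_\tau(|a-b|)^2}{4ab}\ge(1-o(1))\sin^2x.$$
Let $2h_1,2h_2$ be the spherical sides adjacent to $\gamma$. The spherical and Euclidean cosine laws give
$$\sin^2(h_1-h_2)+\sin2h_1\sin2h_2\sin^2\frac\gamma2=(\sin h_1-\sin h_2)^2+4\sin h_1\sin h_2\sin^2x.$$
As $|\sin h_1-\sin h_2|\le|\sin(h_1-h_2)|$, we get $\sin^2x\ge\cos h_1\cos h_2\sin^2(\gamma/2)$. Thus, eventually,
$$\sin\frac{\tilde\gamma}2\ge\sin\frac{\pi}{2q}\,\sin\frac\gamma2\ge\sin\frac\gamma{2q},$$
a contradiction.

*Case 2: the two long scaled chords tend to $s>0$.* The $F$-triangle and the $F_\tau$-triangle have the same long sides, and the ratio of their short sides tends to $1$. In each triangle, the cosines of the two large angles are, up to $o(1)$, plus and minus the difference of the long sides divided by the short side. This quotient is at most $(1+s)^{-2}+o(1)$.

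So the large angles stay away from $0$ and $\pi$, and they differ by $o(1)$ between the two triangles. Using the law of sines for the small angle, we get $\tilde\gamma/\hat\gamma\to1$ for all three angles. It remains to show $\liminf\hat\gamma/\gamma>1/q$.

If $c$ is a long side, then $P\to1+s$, whereas the isosceles comparison triangle has $P\ge(1+c/2)^2$. By (4), $\hat\gamma-\hat\gamma_0$ is bounded below by a positive constant, which suffices.

If $c$ is the short side, then $x\to0$, and (5) gives $\hat\gamma_0/\gamma_0=(1+d)\cos R+o(1)$. The function $(1+d)\cos R$ is log-concave in $\sin R$. So it is at least $\min\{1,(1+\mu)\cos R_q\}>1/q$. This proves the angle inequality.

Now fix $\tau$. By (F3), it suffices to control the affine map from the scaled chord triangle to $\tilde T$. If $a,b,c\le\tau$, this map is a similarity of ratio $1/(1+\tau)$.

Otherwise the largest angle of the chord triangle has sine at least $\tau/\mu$, so its middle angle lies in $[\tau/(2\mu),\pi/2]$. The corresponding angle of $\tilde T$ is again the middle one. By (1) and the angle inequality, it lies in $[\tau\cos R_q/(2\mu q),\pi/2]$. The two adjacent sides change by factors in $[1/(1+\mu),1]$. This bounds the affine map and its inverse. ∎

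Let $S$ be a $(q,\varepsilon)$-surface with $\varepsilon>0$. Gluing the triangles $\tilde T$ gives a flat cone surface $\tilde S$. The barycentric maps give a uniformly bi-Lipschitz homeomorphism $\Psi:S\to\tilde S$.

Write the total angle of $\tilde S$ at $v$ as $2\pi+\kappa(v)$. Then $\kappa(v)\ge\sum_{T\ni v}(\tilde\alpha_{T,v}-\alpha_{T,v}/q)$, a sum of nonnegative terms. Consequently
$$\kappa\ge0,\qquad \sum_{v\in T}\kappa(v)\ge e_T/q\ge c\eta_T^2. \tag{6}$$

We need a second homeomorphism $\Psi':S\to\tilde S$. On $T$ it is the composition $T\to T_q\to\tilde T_q\to\tilde T$, where the middle map is conformal and vertex-preserving, and the outer maps are barycentric. The middle map commutes with the symmetries of the triangles, so the pieces fit together. If $\eta_T$ is small, then
$$\Psi'\text{ has dilatation at most }1+C\eta_T\text{ on }T. \tag{7}$$

## 5. Proof of Theorem 3 and of the upper bound in Theorem 1

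We prove the following statement.

> $(*)$ If $h:\mathbb D\to S$ is a conformal embedding into a $(q,\varepsilon)$-surface with $\varepsilon>0$, and $\lambda|dz|$ is the pulled-back metric, then $(1-|z|^2)\lambda(z)\le C\varepsilon^{-1/4}$.

This excludes conformal embeddings of $\mathbb C$, so it implies Theorem 3. With $q=2$, (F1) and (F2), it gives the upper bound in Theorem 1 at $z=0$, and hence everywhere by Möbius invariance.

Suppose $(*)$ fails. We use the Zalcman–Brody normalization: shrink the disc slightly, move a maximum point of $(1-|z|^2)\lambda$ to the origin, and rescale. This gives $(q,\varepsilon_n)$-surfaces $S_n$ and conformal embeddings $h_n:D(M_n)\to S_n$ with
$$\lambda_n(0)=1,\qquad \lambda_n(z)\le(1-|z|^2/M_n^2)^{-1},\qquad M_n\varepsilon_n^{1/4}\to\infty.$$
Put $A_n(r)=\int_{D(r)}\lambda_n^2$. Since $\Delta\log\lambda_n\ge-\lambda_n^2$, the function $\log\lambda_n+|z|^2$ is subharmonic in $D(M_n/2)$. So for large $n$,
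$$A_n(1)\ge\pi e^{-2},\qquad A_n(r)\le2\pi r^2\quad(r\le M_n/2). \tag{8}$$

**Lemma 6.** *Suppose that $\rho_n\to\infty$, that $M_n/\rho_n\to\infty$, and that for some $B$*
$$\limsup_n A_n(t\rho_n)/A_n(\rho_n)\le Bt^2\quad\text{for all }t\ge1.$$
*Then, along a subsequence, $\varepsilon_nA_n(\rho_n)^2=O(1)$ and $A_n(\rho_n)\ge c_1\rho_n^2$. Here $c_1>0$ depends only on $q$, and not on $B$.*

*Proof.* We pass to subsequences freely. Put $s_n=A_n(\rho_n)^{1/2}$ and $H_n(z)=h_n(\rho_nz)$. By the measurable Riemann mapping theorem,
$$\Psi_n\circ H_n=g_n\circ\chi_n,$$
where the $\chi_n$ are uniformly quasiconformal homeomorphisms of $\mathbb C$ fixing $0$ and $1$, and $g_n$ is a conformal embedding into $\tilde S_n$. We may assume that $\chi_n$ converges locally uniformly to a quasiconformal map $\chi$. The domains of the $g_n$ exhaust $\mathbb C$.

Write the metric pulled back by $g_n$ as $s_ne^{u_n}|d\zeta|$. Then $u_n$ is subharmonic, with $\Delta u_n=\sum\kappa(v)\delta_{g_n^{-1}(v)}$. Since $\Psi_n$ is bi-Lipschitz,
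$$C^{-1}\frac{A_n(t\rho_n)}{s_n^2}\le\int_{\chi_n(D(t))}e^{2u_n}\le C\,\frac{A_n(t\rho_n)}{s_n^2}. \tag{9}$$
So the $u_n$ are locally uniformly bounded above, and no subsequence tends locally uniformly to $-\infty$. We may assume that $u_n\to u$ in $L^1_{\rm loc}$ and almost everywhere, with $u$ subharmonic. Taking $t=1/\rho_n$ in (9) and using (8) shows that $s_n\to\infty$.

*Step 1: triangles shrink to points.* Fix $r,\delta>0$. We claim that, for large $n$, all paths in $D(r)$ of diameter at least $\delta$ satisfy
$$\int e^{u_n}|d\zeta|\ge c', \tag{10}$$
with $c'>0$ independent of $n$.

The Riesz representation in a larger disc gives
$$u_n(\zeta)\ge-C'+\int\log|\zeta-w|\,d\nu_n(w)\quad\text{on }D(r),$$
where the positive measures $\nu_n$ have uniformly bounded masses and supports. Let $\zeta_0$ lie on the path. The path meets every circle $|\zeta-\zeta_0|=t$ with $t<\delta/2$, and there
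$$u_n\ge U_n(t):=-C'+\int\log\big|t-|w-\zeta_0|\big|\,d\nu_n(w).$$
The integrals $\int_0^{\delta/2}U_n\,dt$ are uniformly bounded below. Jensen's inequality now gives (10).

The triangles of $\tilde S_n$ are convex of diameter less than $1$, and $s_n\to\infty$. Apply (10) to lifts of segments in them. It follows that triangles meeting $g_n(D(r))$ eventually lie in $g_n(D(r+1))$, and that the diameters of their preimages tend to $0$ uniformly. Since $\Psi_n$ and $\Psi'_n$ both map each $T$ onto $\tilde T$,
$$\chi_n':=g_n^{-1}\circ\Psi_n'\circ H_n\longrightarrow\chi\quad\text{locally uniformly.}$$

*Step 2: the limit is flat.* Fix a small $\eta>0$. By (6), a triangle with $\eta_T>\eta$ has a vertex with $\kappa\ge c\eta^2$. The set $E$ of atoms of $\Delta u$ of mass at least $c\eta^2$ is discrete. Every point outside $E$ has a neighborhood whose $\Delta u_n$-mass is eventually less than $c\eta^2$.

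By Step 1 and (7), $\chi_n'$ is eventually $(1+C\eta)$-quasiconformal in a fixed neighborhood of any given point outside $\chi^{-1}(E)$. Here we use that edges and vertices are removable. So $\chi$ has dilatation at most $1+C\eta$ almost everywhere. As $\eta$ is arbitrary, $\chi$ is the identity.

Now (9) gives $\int_{D(t)}e^{2u}\le CBt^2$ for $t\ge1$. By the sub-mean value inequality, $u$ is bounded above, and hence constant. Taking $t=1$ in (9) gives $e^u\le C_1$, where $C_1$ depends only on $q$. By Hartogs' lemma, $e^{u_n}\le2C_1$ on $D(3)$ for large $n$.

*Step 3: the first conclusion.* Since $\Delta u_n\to0$, we have $\kappa\to0$ uniformly on the vertices in $g_n(D(5))$. By (6), $\eta_T\to0$ uniformly for the triangles meeting $g_n(D(4))$. Their flat angles tend to $\pi/3$, so eventually every vertex in $g_n(D(4))$ has degree $6$.

On these triangles, $\tilde S_n$ and $S_n^\triangle$ are uniformly bi-Lipschitz equivalent. By (10), Corollary 3 applies at all points of $g_n(D(2))$, with $N$ a fixed multiple of $s_n$. Therefore $\varepsilon_n=O(s_n^{-4})$, as required. Also $\eta_T=O(1/s_n)$ uniformly for the triangles meeting $H_n(\mathbb D)$.

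*Step 4: the second conclusion.* By (7), $\chi_n'$ is $K_n$-quasiconformal in $\mathbb D$, with $K_n=1+O(1/s_n)$. Since $\chi_n'$ tends to the identity, the quasiconformal Schwarz lemma gives $|\chi_n'(z)-\chi_n'(0)|\le8|z|^{1/K_n}$. Hence the set
$$Y_n=\Psi_n'(h_n(\mathbb D))=g_n\big(\chi_n'(D(1/\rho_n))\big)$$
has diameter at most $32C_1s_n\rho_n^{-1/K_n}$.

On the other hand, $\operatorname{diam}Y_n\ge c(q)$. Indeed, the triangles near $Y_n$ are almost regular and their vertices have degree $6$. If $Y_n$ has small diameter, it meets at most six of them, and on these the maps $(\Psi_n')^{-1}$ have a modulus of continuity depending only on $q$. Then $A_n(1)$ would be small, contrary to (8).

Thus $s_n\ge c\rho_n^{1/K_n}$, with $c$ depending only on $q$. In particular $\log\rho_n=O(\log s_n)$, so $(K_n-1)\log\rho_n\to0$. Hence $s_n\ge c\rho_n/2$ for large $n$. ∎

**Proof of $(*)$.** Let $j_n\to\infty$, and let $\rho_n$ maximize $A_n(r)r^{-2-1/j_n}$ on $[j_n,M_n/2]$. (This is a Pólya peak.) By (8), $\rho_n\le(2e^2j_n^3)^{j_n}$. We let $j_n$ grow so slowly that this is at most $M_n^{1/4}$. Lemma 6 applies with $B=1$, so we may assume $A_n(\rho_n)\ge c_1\rho_n^2$.

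Put $r_n=(M_n\varepsilon_n^{-1/4})^{1/2}$. Then $\rho_n<r_n=o(M_n)$ and $\varepsilon_nr_n^4\to\infty$. Let $\rho_n'$ be the largest $r\in[\rho_n,r_n]$ with $A_n(r)\ge\frac12c_1r^2$.

By (8), Lemma 6 applies to $\rho_n'$ with $B=4\pi/c_1$. Along a subsequence, its second conclusion and the continuity of $A_n$ force $\rho_n'=r_n$. Its first conclusion then gives $\varepsilon_nr_n^4=O(1)$, a contradiction. ∎

## 6. Examples

We move the critical values of the extremal elliptic function. Deforming a triangulated surface and bounding its schlicht discs by circumradii is also the approach of Zhang [7] to the Euclidean Bloch constant. The deformation used here is different.

**A bound on discs.** Suppose $\Phi$ maps each triangle of a tiling homeomorphically onto a spherical triangle, preserving orientation, and has local degree $2$ at the vertices. Suppose an inverse branch in a disc with center $w$ sends $w$ into the triangle $\Delta$. *Then the disc contains no vertex of $\Phi(\Delta)$.* Otherwise, along the segment from $w$ to that vertex, the branch would agree with the lift in $\Delta$, by uniqueness of lifts. That lift ends at a critical point, which is impossible.

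If $\Phi(\Delta)$ is nearly equilateral, each of its points lies within the circumradius of some vertex. So the radius of the disc is then at most this circumradius.

**The displacement.** Let $\omega=e^{2\pi i/3}$ and $\Lambda=\mathbb Z+\omega\mathbb Z$. Let $f_0$ be the elliptic function that maps the lattice triangles conformally onto the faces of the regular spherical tetrahedron.

For $v\in\Lambda$, regard $p(v)=f_0(v)$ as a unit vector in $\mathbb R^3$. The map $p$ identifies $\Lambda/2\Lambda$ with the four vertices of the tetrahedron. Define $\xi(v)\perp p(v)$ by
$$\langle\xi(v),p(v+\nu)\rangle=\operatorname{Re}(\bar\nu^2v^2),\qquad \nu\in\{1,\omega,\omega^2\}.$$
These equations are consistent because $\sum_\nu p(v+\nu)=-p(v)$ and $\sum_\nu\bar\nu^2=0$. We have $|\xi(v)|\le C|v|^2$. Let $p_t(v)$ be the unit vector in the direction of $p(v)+t\xi(v)$.

A lattice triangle with center $z_0$ has vertices $v_\nu=z_0\pm i\nu/\sqrt3$, with one choice of sign, and the side opposite $v_\nu$ is parallel to $\nu$. Hence, for each $\nu$, the point $p(v_\nu+\nu)$ is the fourth vertex $p^*$ of the tetrahedron. Therefore
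$$\sum_\nu\langle\xi(v_\nu),p^*\rangle=\operatorname{Re}\sum_\nu(\bar\nu z_0\pm i/\sqrt3)^2=-1.$$

Let $n_t$ and $R(t)$ be the circumcenter and circumradius of the three points $p_t(v_\nu)$. Then $3\cos R(t)=\langle n_t,\sum p_t(v_\nu)\rangle$ and $n_0=-p^*=\sum p(v_\nu)$. Differentiating at $t=0$, and using $|n_t|=1$, we get
$$\cos R(t)=\frac13+\frac t3+O\Big(t^2\max_\nu|\xi(v_\nu)|^2\Big), \tag{11}$$
uniformly as long as $t\max_\nu|\xi(v_\nu)|$ is small.

**Proof of the lower bound in Theorem 1.** Let $M$ be large, and put $t=c_2M^{-4}$ with a small absolute constant $c_2$. On each lattice triangle meeting $D(M+2)$, follow $f_0$ by the barycentric map onto the triangle with vertices $p_t(v)$. This defines a $K$-quasiregular map $\Phi$ with $K=1+O(M^{-2})$ and local degree $2$ at the lattice points. By (11), all image triangles have circumradius at most $b_0-t/6$.

Write $\Phi(Mz)=f(\chi(z))$ for $z\in\mathbb D$, where $f$ is meromorphic and $\chi$ is a $K$-quasiconformal homeomorphism of $\mathbb D$ fixing $0$. The bound on discs gives
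$$\mathfrak B(f)\le b_0-c_2M^{-4}/6.$$
We have $|\chi(1/M)|\le4M^{-1/K}\le C/M$. The values of $f$ at $0$ and at $\chi(1/M)$ are $p_t(0)$ and $p_t(1)$, whose spherical distance exceeds $1$. Hence $\|f\|\ge cM$. Taking $M=(c_2/(6\varepsilon))^{1/4}$ completes the proof. ∎

**Proof of Theorem 4.** We build a surface $X$ from two kinds of faces. The first is the unit equilateral triangle. The second, a *hexagon*, is its double cover branched at the center; it has six unit sides and six angles $\pi/3$. Six faces will meet at every vertex.

Start with six triangles around a vertex, and add layers as follows. Suppose each boundary vertex of the current disc lies in $k\le3$ faces, where $k$ depends on the vertex. Draw $5-k\ge2$ new edges outward from it. Two consecutive new edges start either at the same vertex or at adjacent vertices.

* For a layer of triangles, join their free ends by an edge in the first case, and identify the free ends in the second.
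* For a layer of hexagons, join their free ends by a path of four edges in the first case, and of three edges in the second.

The new boundary vertices again lie in at most three faces, so the layers can be chosen freely.

Using only triangles from some stage on would produce a complete flat surface with finitely many cone points. Such a surface has quadratic area growth and is parabolic. So at any stage we can add a finite block of triangle layers forming a ring of modulus at least $1$. Alternate such blocks with single hexagon layers, counting the initial triangles in the first block. By Grötzsch's inequality, the resulting surface $X$ is conformally equivalent to $\mathbb C$. Every vertex belongs to exactly one block.

The surface $X$ is simply connected, and flat except for cone angles $4\pi$ at the centers of the hexagons. It therefore has a holomorphic developing map $g:X\to\mathbb C$ taking each face onto a lattice triangle.

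Divide each hexagon into six triangles by joining its center to its corners. Then $f_0\circ g$ has local degree $2$ at all vertices, including these centers. It maps each of the new triangles onto one third of a tetrahedral face. Every point of such a third is at distance less than $b_0$ from one of its three vertices. By compactness, this persists under small displacements of the vertices.

For each vertex $v$ of the $j$th block, move its image to $p_{t_j}(g(v))$. Leave the images of the centers fixed. The block is finite, so by (11) we can choose $t_j>0$ such that all its image triangles have circumradius less than $b_0$, and all displacements are below a fixed small constant.

Following $f_0\circ g$ by the corresponding barycentric maps gives a quasiregular map $\Phi$ on $X$. By the bound on discs, $\Phi$ has no inverse branch in a disc of radius $b_0$. Quasiconformal maps preserve conformal type, so $\Phi=f\circ\chi$ with $\chi:X\to\mathbb C$ a homeomorphism and $f$ meromorphic in $\mathbb C$. This $f$ is the required function. ∎
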